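# A $6d$-vertex triangulation of the smooth surface of degree $d$ in $\mathbb{C}P^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Fermat surface of degree $d$ is a branched cover of $\mathbb{C}P^2$, and $\mathbb{C}P^2$ is a union of six balls formed by convex quadrilaterals. From this we construct, for every $d\ge3$, an explicit triangulation of the smooth surface of degree $d$ in $\mathbb{C}P^3$. It has $6d$ vertices, and its edge graph is $K_{d,d,d,d,d,d}$. By Kühnel's inequality, at least $3.9d-3$ vertices are necessary. We then determine, up to a constant factor, the least number of vertices for every simply connected triangulable 4-manifold whose signature and Euler characteristic satisfy $|\sigma|\le\chi/3+O(\chi^{2/3})$. The answer is $\chi^{1/3}$. This class contains all smooth complete intersection surfaces.

*MSC 2020:* 57Q15, 57R05, 05E45, 14J70.

*Keywords:* Triangulated manifolds; Fermat surface; Generalized Heawood inequality; Branched covering.

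## 1 Main Results

**Description of $K_d$.** Fix $d\ge3$. The vertices are the $6d$ symbols $v_{ij}^m$, where $1\le i\ne j\le4$, $m$ is an odd residue modulo $2d$, and $v_{ij}^m=v_{ji}^{-m}$. We call $\{i,j\}$ the *type* of this vertex and $m$ its *label*. A *diagonal* is a pair of vertices of disjoint types. There are $3d^2$ diagonals. A diagonal has *direction* $s\in\{1,2,3\}$ if one of its types is $\{1,s+1\}$.

A *square* is a class $u\in\mathbb{Z}_{2d}^4/\langle(1,1,1,1)\rangle$ with two even and two odd coordinates. There are $3d^3$ squares. The vertices of $u$ are the four $v_{ij}^{u_i-u_j}$ with $u_i-u_j$ odd. They determine $u$, and they form two diagonals. A diagonal with types $\{i,j\}$, $\{k,l\}$ lies in $2d$ squares. These form its *cycle*, in which one passes to the next square by adding $1$ to both $u_i$ and $u_j$.

We choose one diagonal $\delta(u)$ in each square. Represent $u$ by an integer vector and put
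$$p_1=\tfrac12(u_1+u_2-u_3-u_4),\quad p_2=\tfrac12(u_1+u_3-u_2-u_4),\quad p_3=\tfrac12(u_1+u_4-u_2-u_3).$$
Call a diagonal of $u$ with direction $s$ *positive* if $p_{s+1}$ is even, and *negative* otherwise (indices modulo 3). Each square has one diagonal of each sign (Lemma 3.1). Define $\varphi(p)=\pm1$ as follows.

- If $d$ is odd, then $\varphi(p)=(-1)^{\lfloor p_1/d\rfloor+\lfloor p_2/d\rfloor+\lfloor p_3/d\rfloor}$.
- If $d$ is even, let $\mathbb{F}_4=\{0,1,\omega,\omega^2\}$. Put $\eta(t)=0,\omega,1,\omega^2$ according as $\lfloor2t/d\rfloor\equiv0,1,2,3\pmod 4$. Then $\varphi(p)=-1$ if and only if $\eta(p_1)+\omega\,\eta(p_2)+\omega^2\eta(p_3)=0$.

Let $\delta(u)$ be the diagonal of $u$ with sign $\varphi(p)$.

Two squares $u,u'$ that are consecutive on a cycle have six vertices between them. Whenever $\delta(u)\ne\delta(u')$, we take the two sets
$$\delta(u)\cup\delta(u')\cup\{w\},$$
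where $w$ is either of the remaining two of these six vertices. These sets are the facets of $K_d$.

Let $X_d\subset\mathbb{C}P^3$ be the Fermat surface $x_1^d+x_2^d+x_3^d+x_4^d=0$. Every smooth surface of degree $d$ in $\mathbb{C}P^3$ is diffeomorphic to it.

**Theorem 1.** *For each $d\ge3$, the complex $K_d$ is a combinatorial triangulation of $X_d$ with its natural pl structure. Its edge graph is the complete 6-partite graph $K_{d,d,d,d,d,d}$, and its face vector is*
$$(6d,\ 15d^2,\ 10d^3+20d^2,\ 15d^3+15d^2,\ 6d^3+6d^2).$$

Write $\nu(M)$ for the least number of vertices of a simplicial complex homeomorphic to $M$. Kühnel [9] (see also [11]) proved that every $n$-vertex combinatorial 4-manifold satisfies
$$\binom{n-4}{3}\ge10(\chi-2). \tag{1}$$
Since $\chi(X_d)=d^3-4d^2+6d$, Theorem 1 and (1) give
$$3.9\,d-3\le\nu(X_d)\le6d.$$
In particular, the largest Euler characteristic of an $n$-vertex triangulated 4-manifold has order $n^3$. The next theorem shows that (1) gives the right order for a large class of manifolds.

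**Theorem 2.** *For every $C\ge0$ there is a constant $C'$ with the following property. If $M$ is a closed simply connected triangulable 4-manifold with $|\sigma(M)|\le\chi/3+C\chi^{2/3}$, where $\chi=\chi(M)$, then*
$$\big(60(\chi-2)\big)^{1/3}\le\nu(M)\le C'\chi^{1/3}.$$

**Corollary 3.** *The following hold with absolute constants.*

*(a) If $X$ is a smooth complete intersection surface, or a simply connected compact complex surface with $c_1^2\ge c_2$, then $\nu(X)=\Theta(\chi(X)^{1/3})$.*

*(b) The number of homeomorphism types of simply connected closed 4-manifolds having a triangulation with at most $n$ vertices is $\Theta(n^6)$.*

*(c) If $M$ is a closed simply connected smooth 5-manifold with $H_2(M;\mathbb{Z})\cong\mathbb{Z}^b$, $b\ge1$, then $\nu(M)=\Theta(b^{1/3})$.*

Inequality (1) is the four-dimensional form of Heawood's inequality. It is attained by the 9-vertex $\mathbb{C}P^2$ [10] and the 16-vertex K3 surface [3], and only a few sharp cases are known (cf. [15]). The direct constructions for connected sums use a number of vertices linear in $\chi$ (e.g. [4]), and products of surfaces give $\chi$ of order $n^2$.

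Theorem 1 is an analogue of the triangular embedding of $K_{d,d,d}$ [12], which is a triangulation of the Fermat curve. The plan of triangulating a complex manifold through a branched covering follows Bagchi and Datta [1]. The decomposition of $\mathbb{C}P^2$ by convex polygons is, up to the choice of compactification, that of Kerr and Zharkov [8]. What is added here is the choice of diagonals that makes its lift collapse to a simplicial complex.

Several questions are not settled here. We do not determine the sharp constant for $X_d$, and Theorem 2 does not reach definite intersection forms. We also leave open the question in [1] of a 17-vertex $\mathbb{C}P^3$.

## 2 Preliminaries and some basic results

### 2.1 Quoted results

We use elementary pl topology as in [13], together with the following facts.

- Semialgebraically homeomorphic compact polyhedra are pl homeomorphic [14]. So a smooth projective variety has a well defined *natural* pl structure, that of any semialgebraic triangulation.
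- By the three-dimensional Poincaré conjecture, every triangulation of a closed 4-manifold is combinatorial. Every pl 4-manifold is smoothable.
- Closed simply connected smooth 4-manifolds with isomorphic intersection forms are homeomorphic [6]. Such a form is determined by its rank, signature and parity; in the definite case this is Donaldson's theorem [5]. If the form is even, then $16\mid\sigma$ by Rokhlin's theorem.
- $X_d$ is simply connected, with $b_2=d^3-4d^2+6d-2$ and $\sigma=-d(d^2-4)/3$. Its form is even if and only if $d$ is even [7].

### 2.2 Lenses

Let $O=\{r\in[0,1]^4:\sum r_i=2\}$. This is an octahedron, with one vertex $o_{ij}$ (where $r_i=r_j=1$) for each type $\{i,j\}$. Disjoint types give opposite vertices. Each plane $r_i+r_j=1$ meets $O$ in a square and cuts it into two pyramids.

The function $\rho(r)=\min_i\min(r_i,1-r_i)$ is concave and piecewise linear on $O$, and it vanishes exactly on $\partial O$. The *standard lens* is the convex 4-polytope
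$$\mathbb{L}=\{(r,s):r\in O,\ |s|\le\rho(r)\}.$$
Its boundary consists of the *top* $s=\rho(r)$ and the *bottom* $s=-\rho(r)$. The coordinate $r$ identifies each of them with $O$.

**Lemma 2.1 (The flattening Lemma).** *Let $\mathbb{L}$ be pl embedded in a closed pl 4-manifold $M$. Delete the interior of $\mathbb{L}$, and identify $(r,\rho(r))$ with $(r,-\rho(r))$ for every $r\in O$. The resulting polyhedron is pl homeomorphic to $M$.*

**Proof.** Let $O'$ be an octahedron containing $O$ in its interior, extend $\rho$ to $O'$ by zero, and put $Q=O'\times[-1,1]$. The closure of $M\setminus\mathbb{L}$ is a pl manifold with boundary $\partial\mathbb{L}$. Using a collar of this boundary, extend the embedding of $\mathbb{L}$ to $Q$.

The operation changes only the interior of $Q$. The map $(r,s)\mapsto(r,s-\operatorname{sign}(s)\rho(r))$ identifies the modified $Q$ with
$$\{(r,s):r\in O',\ |s|\le1-\rho(r)\},$$
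which is a pl ball. So one pl ball has been replaced by another with the same boundary. By coning, this does not change the pl type. $\square$

### 2.3 Convex quadrilaterals

Let $P\cong\mathbb{C}P^2$ be the plane $z_1+z_2+z_3+z_4=0$ in $\mathbb{C}P^3$. Normalize its points by $\sum|z_j|=2$. By the triangle inequality, $r(z)=(|z_1|,\dots,|z_4|)$ lies in $O$.

Let $L\subset P$ be the set of points that can be written as $z_j=r_je^{i\theta_j}$ with
$$\theta_1\le\theta_2\le\theta_3\le\theta_4\le\theta_1+2\pi. \tag{2}$$
Such a point is a convex, possibly degenerate, quadrilateral with sides $z_1,\dots,z_4$ in counterclockwise order, taken up to rotation.

Since $\sum z_j=0$, the gap in (2) between cyclically consecutive non-zero sides is at most $\pi$. Hence $z$ determines $\theta_j-\theta_k$ whenever $z_jz_k\ne0$. When no side vanishes, we call the four gaps the *exterior angles*.

**Lemma 2.2.** *There is a semialgebraic homeomorphism $\mathbb{L}\to L$ that preserves $r$. Over the interior of $O$, the top corresponds to the points with $\theta_1=\theta_2$ or $\theta_3=\theta_4$. The bottom corresponds to the points with $\theta_2=\theta_3$ or $\theta_4=\theta_1+2\pi$.*

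**Proof.** Let $F$ be the fibre of $L$ over $r$. If some $r_j=0$, we have a triangle with given sides and orientation. If some $r_j=1$, the quadrilateral is flat. So $F$ is a single point when $r\in\partial O$.

Let $r$ be an interior point, and put $t=|z_1+z_2|$. This length determines $\theta_2-\theta_1$ and $\theta_4-\theta_3$. If $t>0$, the equation $z_1+z_2=-(z_3+z_4)$ then determines $z$. If $t=0$, both of these angles equal $\pi$ and the other two vanish. Thus $t$ is injective on $F$.

Exactly one point $z^+(r)$ of $F$ has $\theta_1=\theta_2$ or $\theta_3=\theta_4$. Indeed, either condition forces the largest possible value $t=\min(r_1+r_2,r_3+r_4)$. If, say, $r_1+r_2\le1$, this value is attained by the triangle with sides $r_1+r_2,r_3,r_4$.

By cyclic symmetry, exactly one point $z^-(r)$ has $\theta_2=\theta_3$ or $\theta_4=\theta_1+2\pi$. These two points differ, because two adjacent zero angles would give some $r_j=1$.

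At any other point of $F$ all exterior angles are positive. None of them equals $\pi$, since that would make the quadrilateral flat. So the quadrilateral is strictly convex, and $t$ can be varied in both directions. Such points exist: take the quadrilateral with these sides inscribed in a circle.

Therefore $t(F)$ is a compact set with non-empty interior and no boundary points other than $t(z^\pm)$. It is the interval $[t(z^-),t(z^+)]$.

Over $\partial O$, let $z^\pm(r)$ be the unique point of the fibre. The maps $z^\pm$ are semialgebraic and have closed graphs, so they are continuous. Rescaling each interval affinely to $[-\rho(r),\rho(r)]$ gives the homeomorphism. $\square$

## 3 Proofs

**A sketch of the proof of Theorem 1.** Six copies of $L$ cover $P$. They lift to a decomposition of $X_d$ into $6d^3$ lenses with only $6d$ vertices. The top and the bottom of each lens are octahedra, each split by one square. The chosen diagonals triangulate these octahedra.

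If the top and bottom receive different triangulations, we fill the lens with two 4-simplices. If they receive the same one, we flatten the lens. Before flattening, a diagonal occurs as an edge in many squares. The rule $\delta$ makes these squares consecutive, so flattening merges all the copies into one edge. The same happens for every other repeated simplex.

**Lemma 3.1.** *The diagonal $\delta(u)$ is well defined. For each diagonal $e$, the squares with $\delta(u)=e$ form a non-empty interval of the cycle of $e$, and this interval omits at least two squares.*

**Proof.** The $p_s$ are integers, because $\sum u_j$ is even. We have
$$\begin{aligned}u_1-u_2&=p_2+p_3,& u_1-u_3&=p_1+p_3,& u_1-u_4&=p_1+p_2,\\ u_3-u_4&=p_2-p_3,& u_2-u_4&=p_1-p_3,& u_2-u_3&=p_1-p_2.\end{aligned}$$
So $u$ has a diagonal of direction $s$ exactly when $p_{s+1}$ and $p_{s+2}$ have different parity. The cyclic sequence of parities of $p_1,p_2,p_3$ is therefore not constant. It has one step from even to odd and one from odd to even. This gives one diagonal of each sign.

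Changing the representative of $u$ changes $p$, modulo $2d$, by $0$ or $(d,d,d)$. The function $\varphi$ has period $2d$ in each variable.

- For odd $d$, adding $(d,d,d)$ reverses both $\varphi$ and the signs of the diagonals.
- For even $d$, it preserves the signs. It also preserves $\varphi$, because $\eta(t+d)=\eta(t)+1$ and $1+\omega+\omega^2=0$.

Hence $\delta(u)$ is well defined.

Along the cycle of a diagonal of direction $s$, the coordinate $p_s$ runs through $\mathbb{Z}_{2d}$ while the other two stay fixed. In particular the sign of this diagonal is constant. The two values of $\varphi$ are taken on complementary intervals. Their lengths are $d$ and $d$ for odd $d$, and $d/2$ and $3d/2$ for even $d$. All these lengths are at least $2$. $\square$

Let $\pi:X_d\to P$ be given by $z_j=x_j^d$. It is the quotient map for the group $G=\mu_d^4/\mu_d$, which multiplies the coordinates by $d$-th roots of unity. Let $\Gamma=G\rtimes S_4$, where $S_4$ permutes the coordinates.

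Put $\zeta=e^{\pi i/d}$. We identify $v_{ij}^m$ with the point of $X_d$ at which $x_i/x_j=\zeta^m$ and the other two coordinates vanish. We identify the square $u$ with
$$\Big\{x:\ x_j=r_j^{1/d}\zeta^{u_j},\ r\in O,\ \sum(-1)^{u_j}r_j=0\Big\}.$$
The group $G$ acts on squares by adding vectors with even coordinates.

**Lemma 3.2.** *$X_d$ is semialgebraically homeomorphic to a regular pl cell complex $Y$ with the following cells.*

1. *Over $\partial O$: the $6d$ vertices, $12d^2$ edges and $4d^3+8d^2$ triangles. Each of these is determined by its vertex set.*
2. *The $3d^3$ squares.*
3. *Four pyramids over each square.*
4. *One lens for each pair of consecutive squares on a cycle. Its top is the union of two pyramids over one of these squares, and its bottom is the union of two pyramids over the other.*

*Every cell other than a lens is mapped by $r\circ\pi$ homeomorphically onto a polytope in $O$.*

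**Proof.** Sorting the $z_j$ by argument shows that the six images of $L$ under $S_4$ cover $P$.

Over $\partial O$, the map $r:P\to O$ has two-point fibres above the interior of a facet $r_j=0$, one for each orientation of a triangle. Its other fibres over $\partial O$ are single points. This gives 6 vertices, 12 edges and $4+8$ triangles.

Over the interior of $O$, partition $P$ by the cyclic order of the four arguments, allowing ties. Three arguments cannot coincide there. By Lemma 2.2, the parts with two, three and four distinct arguments are 3 open squares, 12 open pyramids and 6 open lenses. Together with the cells over $\partial O$, these form a regular cell decomposition of $P$.

For $z\in L$, choose $\theta$ as in (2) and put $x_j=r_j^{1/d}e^{i\theta_j/d}$. This point of $X_d$ does not depend on the choice, since the differences of the $\theta_j$ belonging to non-zero sides are determined. We obtain a semialgebraic section of $\pi$ over $L$. It has a closed graph and so is continuous. Call its image $\Lambda$.

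On an open cell of $P$, the set $J$ of non-zero coordinates is constant. Its preimage is the disjoint union of $d^{|J|-1}$ translates of one lift. The stabilizer of a lift consists of the elements of $G$ that are constant on $J$.

Thus the translates of $\Lambda$ under $\Gamma$, with their faces, form a regular cell complex. It has the stated numbers of cells over $\partial O$, and also $3d^3$ squares, $12d^3$ pyramids and $6d^3$ lenses. Parametrize each lens by $\mathbb{L}$ so that $r$ is preserved. The gluing maps then preserve $r$, so they are pl. This defines $Y$.

The group $\Gamma$ is transitive on squares, so each square is the base of four pyramids. The lens $\Lambda$ has vertices $v_{ij}^{-1}$, $i<j$. Its squares are $(0,0,1,1)$ and $(0,1,1,2)$, which are consecutive on the cycle of $\{v_{13}^{-1},v_{24}^{-1}\}$. There are $3d^2\cdot2d=6d^3$ pairs of consecutive squares, and $\Gamma$ is transitive on them. So these pairs correspond bijectively to the lenses.

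It remains to distinguish the cells over $\partial O$. The types of the vertices of such a cell form a connected graph on $J$. Hence an element of $G$ that fixes these vertices is constant on $J$, and so it fixes the cell. Different lifts of one cell therefore have different vertex sets.

Different cells of $P$ over $\partial O$ have different sets of types, except for the two triangles over a facet $r_l=0$. For a triangle $v_{ij}^av_{jk}^bv_{ki}^c$, the sum $a+b+c$ is $G$-invariant. It equals $-1$ over one of these two triangles and $+1$ over the other. $\square$

Fix a diagonal $e$. Write $S_t$, $t\in\mathbb{Z}_{2d}$, for the squares of its cycle, and $f_t$ for the other diagonal of $S_t$. For $e=\{v_{13}^{-1},v_{24}^{-1}\}$ we have $S_t=(0,t,1,t+1)$, and
$$f_t=\{v_{14}^{-t-1},v_{23}^{t-1}\}\ \ (t\text{ even}),\qquad f_t=\{v_{12}^{-t},v_{34}^{-t}\}\ \ (t\text{ odd}).$$
By symmetry, the $f_t$ are pairwise disjoint for every $e$.

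The lens $\Lambda_t$ between $S_t$ and $S_{t+1}$ has vertex set $e\cup f_t\cup f_{t+1}$. It follows that the four pyramids over $S_t$ have the four vertices of $f_{t-1}\cup f_{t+1}$ as their apexes. Put
$$I_e=\{t:\delta(S_t)=e\}.$$

Now cut each square $S$ along $\delta(S)$, and cut each pyramid into two tetrahedra accordingly. The top and the bottom of a lens are then each triangulated by four tetrahedra around an axis. For $\Lambda_t$ the axes are $\delta(S_t)$ and $\delta(S_{t+1})$.

- If the axes differ, the boundary of the lens is the join of the boundary of the tetrahedron $\delta(S_t)\cup\delta(S_{t+1})$ with the two remaining vertices. Triangulate the lens by the two 4-simplices on this tetrahedron. This is possible since both are pl balls with the same boundary.
- If the axes agree, both equal $e$, and $t,t+1\in I_e$. Call such a lens *flat*, and leave it as it is.

Let $Y'$ be the resulting complex. It is pl homeomorphic to $Y$, and its cells are simplices and flat lenses. The vertices of each simplex have distinct types. Call two simplices *linked* if they are corresponding faces of the top and the bottom of a flat lens.

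**Lemma 3.3.** *Two simplices of $Y'$ have the same vertex set if and only if they are equal or are joined by a chain of links.*

**Proof.** Linked simplices have the same vertices. For the converse, we distinguish cases by the number of diagonals in the vertex set. This number is at most two.

**Case 0: no diagonal.** The simplex lies over $\partial O$, and Lemma 3.2 applies.

**Case 1: exactly one diagonal $e$.** The simplex lies in a square $S_t$ with $t\in I_e$, or in a pyramid over such a square. The possible vertex sets, and all their occurrences, are as follows.

- The edge $e$ occurs once in each $S_t$ with $t\in I_e$. Consecutive copies are linked, and $I_e$ is an interval.
- A triangle $e\cup\{w\}$ with $w\in f_t$ occurs in $S_t$ if $t\in I_e$. It occurs in the pyramid over $S_{t\pm1}$ with apex $w$ if $t\pm1\in I_e$. Suppose there is more than one copy. Then $t\in I_e$, because the complement of $I_e$ is an interval of length at least two. So every other copy is linked to the one in $S_t$, through $\Lambda_{t-1}$ or $\Lambda_t$.
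- A tetrahedron $e\cup\{w,w'\}$ with $w\in f_t$ and $w'\in f_{t+1}$ occurs over $S_t$ if $t\in I_e$, and over $S_{t+1}$ if $t+1\in I_e$. If both copies occur, they are linked through $\Lambda_t$.

**Case 2: two diagonals.** The simplex is the interior tetrahedron of a non-flat lens, or one of the two 4-simplices on it. It suffices to show that the vertex set of the tetrahedron determines the lens.

The types of its vertices form a 4-cycle. By symmetry we may write them as $v_{12}^a,v_{23}^b,v_{34}^c,v_{41}^h$. The sum $a+b+c+h\in\mathbb{Z}_{2d}$ is $G$-invariant. The tetrahedron arises in one of two ways.

*(i) It is $f_t\cup f_{t+1}$ for a lens $\Lambda_t$ with $t,t+1\notin I_e$.* This lens lies over $L$ or over the mirror image of $L$. The sum is $-2$ in the first case and $+2$ in the second. The group $G$ is transitive on the lenses of each kind, and it acts freely on these vertex sets.

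*(ii) It is the vertex set $e\cup f_t$ of a square $S_t$ with $t\notin I_e$.* Then the sum is $0$. The lens is $\Lambda_{t-1}$ with $t-1\in I_e$, or $\Lambda_t$ with $t+1\in I_e$. The vertex set determines the square, and $e$ is its unchosen diagonal. By Lemma 3.1, at most one of $t-1,t+1$ lies in $I_e$.

Since $d\ge3$, the residues $-2,0,2$ are distinct modulo $2d$. So the lens is determined in every case. $\square$

**Proof of Theorem 1.** Flatten the flat lenses of $Y'$ one at a time. We check that each is still embedded when its turn comes.

Earlier steps identify only simplices with the same vertex set. So a flat lens $\Lambda_t$ on the cycle of $e$ could fail to be embedded only if an interior face of its top had already been identified with the corresponding face of its bottom. Every such face contains $e$. The copies of $e$ in $S_t$ and $S_{t+1}$ would therefore have been identified.

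Copies of $e$ are identified only across flat lenses on the cycle of $e$. These lenses form a path, because $I_e$ is a proper interval. Hence $\Lambda_t$ is the only connection between these two copies, and it is still embedded.

By Lemma 2.1, no step changes the pl type. By Lemma 3.3, the final complex is a simplicial complex. Its facets are exactly those in the description of $K_d$. With Lemma 3.2, this shows that $K_d$ triangulates $X_d$ with its natural pl structure.

The $12d^2$ edges over $\partial O$ are all the pairs of vertices with distinct, intersecting types. All $3d^2$ diagonals are edges, since each $I_e$ is non-empty. This gives the edge graph.

We have $\sum_e|I_e|=3d^3$. So the number of flat lenses is $\sum_e(|I_e|-1)=3d^3-3d^2$, and
$$f_4=2\big(6d^3-(3d^3-3d^2)\big)=6d^3+6d^2,\qquad f_3=\tfrac52f_4.$$
By Case 1 above, a diagonal $e$ lies in $2(|I_e|+2)$ triangles. Hence
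$$f_2=(4d^3+8d^2)+(6d^3+12d^2)=10d^3+20d^2.\qquad\square$$

**Proof of Theorem 2.** The lower bound follows from (1).

For the upper bound, put $b=b_2(M)$. There are finitely many homeomorphism types with bounded $b$, so we may assume that $b$ is large in terms of $C$. A connected sum of triangulations, with any choice of orientations, needs at most the sum of their numbers of vertices. It therefore suffices to find a connected sum with the rank, signature and parity of $M$, using $O(b^{1/3})$ vertices in all.

Record the rank and signature by the additive quantities
$$\alpha=2b^--b^+=\tfrac12(b-3\sigma),\qquad\beta=2b^+-b^-=\tfrac12(b+3\sigma).$$
Reversing the orientation interchanges them. The hypothesis gives $\min(\alpha,\beta)\ge-C_1b^{2/3}$, with $C_1$ depending only on $C$. For $X_d$ we have
$$\alpha_d=d^3-2d^2+d-1,\qquad\beta_d=-(2d^2-5d+1).$$
So $0<\alpha_d\le d^3$ and $d^2/3\le-\beta_d\le2d^2$ for $d\ge3$.

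We subtract from $(\alpha,\beta)$ the vectors of Fermat surfaces, with either orientation. We use only odd degrees if the form of $M$ is odd, and only even degrees if it is even.

*Step 1: make both coordinates non-negative.* Suppose that $\beta<0$, say, so that $\alpha\ge b$. Put $\varepsilon=1/(12C_1+1)$, and let $d$ be the largest allowed degree with $d\le\varepsilon b^{1/3}$. For large $b$ we have $d\ge\max(3,\varepsilon b^{1/3}/2)$.

Subtract $\lceil12C_1/\varepsilon^2\rceil$ copies of $X_d$. This increases $\beta$ by at least $C_1b^{2/3}$. It decreases $\alpha$ by at most $(12C_1\varepsilon+\varepsilon^3)b\le b$. The cost is $O(b^{1/3})$ vertices.

*Step 2: reduce to a bounded remainder.* Now $\alpha,\beta\ge0$. Put $\mu=\alpha+\beta\le b$. If $\alpha\ge35=\alpha_4$, subtract the $X_d$ of largest allowed degree with $\alpha_d\le\alpha$. Then $d=O(\mu^{1/3})$. The new $\alpha$ is $O(\mu^{2/3})$, and $\beta$ increases by $O(\mu^{2/3})$. Next do the same with $\alpha$ and $\beta$ interchanged.

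This round costs $O(\mu^{1/3})$ vertices, keeps both coordinates non-negative, and replaces $\mu$ by $O(\mu^{2/3})$. Every subtraction decreases $\mu$. Repeat until both coordinates are below $35$. The total cost is $O(b^{1/3})$.

*Step 3: realize the remainder.* The remainder corresponds to bounded integers
$$p=\tfrac13(\alpha+2\beta)\ge0,\qquad q=\tfrac13(2\alpha+\beta)\ge0,$$
which satisfy $|p-q|\le(p+q)/3$.

In the odd case, use $p\,\mathbb{C}P^2\,\#\,q\,\overline{\mathbb{C}P^2}$. In the even case, Rokhlin's theorem gives $|p-q|=16j$ for an integer $j$, and then $\min(p,q)\ge16j\ge3j$. Use $j$ suitably oriented K3 surfaces and $\min(p,q)-3j$ copies of $S^2\times S^2$.

The full connected sum has the rank, signature and parity of $M$, so it is homeomorphic to $M$. $\square$

**Proof of Corollary 3.** (a) For a complex surface, $\chi=c_2$ and $3\sigma=c_1^2-2c_2$. A simply connected one satisfies $c_1^2\le3c_2$, by the Bogomolov–Miyaoka–Yau inequality and the classification of surfaces. So $c_1^2\ge c_2$ gives $|\sigma|\le\chi/3$, and Theorem 2 applies.

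A complete intersection surface is simply connected. Let its degrees be $a_i+1$, with $a_1\ge a_2\ge\dots\ge1$. Put $a=\sum a_i$, $q=\sum a_i^2$ and $D=\prod(a_i+1)$. The adjunction formula gives
$$3\sigma=-(q+2a-3)D,\qquad2\chi=(a^2-4a+6+q)D.$$
Hence
$$2(3|\sigma|-\chi)=(q-a^2+8a-12)D,\qquad\text{where}\quad a^2-q\ge a(a-a_1).$$
If $a-a_1\ge8$, this quantity is negative. Otherwise $a+1\le D\le2^7(a+1)$. The quantity is then at most a constant times $a^2$, while $\chi$ has order $a^3$. So Theorem 2 applies with an absolute constant $C$.

(b) By (1), such a manifold has $b^\pm=O(n^3)$. It is determined by $b^+$, $b^-$ and its parity, which gives the upper bound. For a small absolute $c>0$, Theorem 2 realizes all the manifolds $p\,\mathbb{C}P^2\,\#\,q\,\overline{\mathbb{C}P^2}$ with $cn^3\le p\le q\le2cn^3$. This gives the lower bound.

(c) An $n$-vertex complex has $b_2\le\binom n3$, which gives the lower bound. By Barden's classification [2], $M$ is determined by $b$ and by whether $w_2$ vanishes.

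Let $N$ be a simply connected triangulated 4-manifold with $n$ vertices, and let $N^\circ$ be $N$ with an open facet removed. Then $\partial(N^\circ\times D^2)$ is simply connected, has the same second homology as $N$, and is spin exactly when $N$ is. The staircase triangulation of the product of $N^\circ$ with a triangle triangulates this boundary with at most $3n$ vertices.

If $M$ is not spin, take $N$ odd with rank $b$ and $|\sigma|\le1$. If $M$ is spin, take $N$ to be a sum of $\lfloor b/2\rfloor$ copies of $S^2\times S^2$, and add one summand $S^2\times S^3$ to the boundary when $b$ is odd. In both cases Theorem 2 gives $n=O(b^{1/3})$. $\square$

## References

[1] B. Bagchi and B. Datta, A triangulation of $\mathbb{C}P^3$ as symmetric cube of $S^2$, arXiv:1012.3235.

[2] D. Barden, Simply connected five-manifolds, *Ann. of Math.* 82 (1965), 365–385.

[3] M. Casella and W. Kühnel, A triangulated K3 surface with the minimum number of vertices, *Topology* 40 (2001), 753–772.

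[4] B. Datta and S. Sarkar, Equilibrium triangulations of some quasitoric 4-manifolds, arXiv:1507.07071.

[5] S. K. Donaldson, An application of gauge theory to four-dimensional topology, *J. Differential Geom.* 18 (1983), 279–315.

[6] M. H. Freedman, The topology of four-dimensional manifolds, *J. Differential Geom.* 17 (1982), 357–453.

[7] R. E. Gompf and A. I. Stipsicz, *4-Manifolds and Kirby Calculus*, Amer. Math. Soc., 1999.

[8] G. Kerr and I. Zharkov, Phase tropical hypersurfaces, arXiv:1610.05290.

[9] W. Kühnel, Triangulations of manifolds with few vertices, in *Advances in Differential Geometry and Topology*, World Scientific, 1990, 59–114.

[10] W. Kühnel and T. F. Banchoff, The 9-vertex complex projective plane, *Math. Intelligencer* 5 (1983), 11–22.

[11] F. H. Lutz, Triangulated manifolds with few vertices: combinatorial manifolds, arXiv:math/0506372.

[12] G. Ringel and J. W. T. Youngs, Das Geschlecht des symmetrischen vollständigen dreifärbbaren Graphen, *Comment. Math. Helv.* 45 (1970), 152–158.

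[13] C. P. Rourke and B. J. Sanderson, *Introduction to Piecewise-Linear Topology*, Springer, 1972.

[14] M. Shiota and M. Yokoi, Triangulations of subanalytic sets and locally subanalytic manifolds, *Trans. Amer. Math. Soc.* 286 (1984), 727–750.

[15] J. Spreer and L. Tobin, Vertex bounds in triangulated $d$-manifolds and an application to 4-manifold complexity, arXiv:2401.11152.
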